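\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\P{\mathbb P}\def\HH{\mathbb H}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cV{\mathcal V}
\def\<{\langle}\def\>{\rangle}
\def\IC{\mathit{IC}}\def\IH{\mathit{IH}}
\def\orb{{\rm orb}}\def\pure{{\rm pure}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Conv}{Conv}

\begin{document}

\title[Mirror symmetry for singular toric hypersurfaces]
{Mirror symmetry for singular Calabi--Yau toric hypersurfaces}
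\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a lattice polytope whose Fine interior is the origin. Nondegenerate hypersurfaces with Newton polytope $P$ have Calabi--Yau minimal models, but their stringy $E$-functions may fail the mirror test. We prove that the mirror duality of Hodge numbers holds for \emph{every} such $P$, with no condition on singularities, if one uses orbifold cohomology modulo the radical of its intersection form. In the quasi-smooth case this gives the stringy Hodge numbers. We deduce the duality from a stronger statement: for any two Gorenstein cones with nonnegative pairing, mirror symmetry exchanges the weight filtration and the perverse filtration. We also give a combinatorial formula for all these Hodge numbers and show that general mirror hypersurfaces have the same minimal exponent.
\end{abstract}

\maketitle

\section{Historical motivations}

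Let $M$ and $N$ be dual lattices of rank $d\ge 2$, and put $n=d-1$. A reflexive polytope $P\subset M_\R$ and its polar $P^*\subset N_\R$ define two families of $n$-dimensional Calabi--Yau hypersurfaces $Z$ and $Z^\vee$ \cite{Bat94}. Batyrev and Borisov \cite{BB96} proved that their stringy Hodge numbers satisfy
\begin{equation}\label{test}
h^{p,q}_{\rm st}(Z)=h^{n-p,q}_{\rm st}(Z^\vee).
\end{equation}
The construction of Berglund, H\"ubsch and Krawitz \cite{BH93,Kra09} gives further mirror pairs. Their Newton polytopes are simplices which need not be reflexive.

The natural range of the problem is much larger. The \emph{Fine interior} of a $d$-dimensional lattice polytope $P$ is
\[
F(P)=\{x\in M_\R \mid \<x,\nu\>\ge \min_{m\in P}\<m,\nu\>+1\ \ \forall\, \nu\in N\setminus\{0\}\}.
\]
A nondegenerate hypersurface with Newton polytope $P$ has a Calabi--Yau minimal model exactly when $F(P)$ is a lattice point, which we take to be $0$ \cite{Bat17,Bat20}. Mavlyutov \cite{Mav11} proposed $\Conv(P^*\cap N)$ as the Newton polytope of the mirror. However, Batyrev \cite{Bat17} found pairs of this kind for which \eqref{test} fails already for Euler numbers. In \cite[\S 10.3]{Bat20} he posed the problem of deciding which polytopes with $F(P)=\{0\}$ admit mirrors.

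Most work on this problem looks for additional conditions on $P$. Borisov \cite{Bor13} and Artebani, Comparin and Guilbot \cite{ACG16} described common generalizations of the two classical constructions. Batyrev \cite{Bat20b} proved \eqref{test} for quasi-smooth hypersurfaces in weighted projective spaces.

The results closest to ours concern Clarke's dual pairs of toric Landau--Ginzburg models \cite{Cla16}. Harder and Lee \cite{HL24} proved a duality for their irregular Hodge numbers. Wang \cite{Wan26} computed these numbers by a Koszul complex, and decomposed it using the same sheaves on fans that we use below. For a singular hypersurface, these results describe the Hodge filtration on orbifold homology, but not the weights. The resulting numbers satisfy neither Hodge symmetry nor Poincar\'e duality in general. For a quintic threefold with one node, for example, the middle row is $1,101,100,1$.

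There are reasons to expect that the weights also have a mirror description. Harder, Katzarkov and Przyjalkowski \cite{HKP20} conjectured that mirror symmetry of log Calabi--Yau manifolds exchanges weight and perverse filtrations. Morrison \cite{Mor99} predicted that it exchanges the smoothing and the resolution in a conifold transition. Braden's Koszul duality \cite{Bra07} relates mixed sheaves on the toric varieties of two dual cones. These ideas guided the present paper. Our main combinatorial tool is a theorem of Borisov \cite{Bor14} on dual cones, which we apply to cones that are not dual.

\section{Introduction}

Following \cite{ACG16}, we call two lattice polytopes $P\subset M_\R$ and $Q\subset N_\R$ a \emph{good pair} if both contain $0$ in their interior and $\<P,Q\>\ge-1$. A polytope $P$ belongs to a good pair if and only if $F(P)=\{0\}$. The largest possible partner is $Q=\Conv(P^*\cap N)$.

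Choose a regular lattice triangulation of $Q$ in which $0$ is a vertex of every maximal simplex. It defines a projective simplicial toric variety $V$ and a smooth toric stack $\cV$. A nondegenerate Laurent polynomial with Newton polytope $P$ is a section $s$ of the anticanonical bundle $L$ of $\cV$. Let $Z\subset V$ be its zero locus. Exchanging $P$ and $Q$, we obtain $Z^\vee\subset V^\vee$. We call $Z$ \emph{quasi-smooth} if the substack $\{s=0\}$ is smooth. Usually it is not.

The twisted sectors of $\cV$ correspond to the lattice points
\[
\nu=t_1\nu_1+\dots+t_r\nu_r,\qquad 0<t_i<1,\quad r\ge0,
\]
where $\nu_1,\dots,\nu_r$ are the primitive generators of a cone of the fan. Let $V_\nu$ be the orbit closure of this cone. Put $Z_\nu=Z\cap V_\nu$ and $a_\nu=\lfloor\sum t_i\rfloor$. The \emph{orbifold cohomology} of $Z$ is the mixed Hodge structure
\[
H^k_\orb(Z)=\bigoplus_\nu H^{k-2a_\nu}(Z_\nu,\Q)(-a_\nu).
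\]
Every sector has a virtual fundamental class.
\begin{itemize}
\item If $\sum t_i\notin\Z$, then $Z_\nu=V_\nu$, and we take $[V_\nu]$.
\item If $\sum t_i\in\Z$, we take the divisor of $s|_{V_\nu}$, or $c_1(L)\cap[V_\nu]$ if $s$ vanishes on $V_\nu$.
\end{itemize}
Pair the sector $\nu$ with the inverse sector $\sum(1-t_i)\nu_i$, and evaluate cup products on this class. This defines the intersection form
\[
H^k_\orb(Z)\otimes H^{2n-k}_\orb(Z)\to\Q(-n).
\]

\begin{defi}
The \emph{pure cohomology} $H^*_\pure(Z)$ is the quotient of $H^*_\orb(Z)$ by the radical of the intersection form.
\end{defi}

All classes in $H^k_\orb(Z)$ of weight less than $k$ lie in the radical. So $H^k_\pure(Z)$ is a pure Hodge structure of weight $k$. Its Hodge numbers $h^{p,q}_\pure(Z)$ are nonnegative integers that satisfy Hodge symmetry and Poincar\'e duality. For quasi-smooth $Z$ they are the stringy Hodge numbers (Proposition \ref{smooth}).

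\begin{main}\label{A}
For every good pair $(P,Q)$ and all $p,q$ one has
\[
h^{p,q}_\pure(Z)=h^{n-p,q}_\pure(Z^\vee).
\]
These numbers depend only on $P$ and $Q$.
\end{main}

Theorem \ref{A} applies to the minimal models constructed in \cite{Bat20}, and to all Mavlyutov pairs. In this Hodge-theoretic sense, \emph{every} polytope with $F(P)=\{0\}$ admits a mirror.

The classes discarded in $H^*_\pure$ also obey mirror symmetry. We prove this for any two Gorenstein cones $K,C$ of dimension $D$ with $\<K,C\>\ge0$. Such a pair defines a toric Landau--Ginzburg model whose cohomology has a Hodge, a weight and a perverse filtration. Let $h^{p,q}_{j,\delta}(K,C)$ count the classes of degree $k=p+q$ with Hodge index $p$, perverse index $k+j$ and weight $k+\delta$ (Definition \ref{numbers}).

\begin{main}\label{B}
For every such pair of cones one has
\[
h^{p,q}_{j,\delta}(K,C)=h^{D-p,q}_{\delta,j}(C,K).
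\]
\end{main}

Theorem \ref{A} is the case $j=\delta=0$ for the cones over $P$ and $Q$. Summing over $j$ and $\delta$ gives a duality of the kind proved in \cite{HL24}. Theorem \ref{B} also covers the cones of nef-partitions and Berglund--H\"ubsch--Krawitz pairs of Calabi--Yau type, including those with non-isolated singularities.

Finally, we compare the singularities. Let $\widetilde\alpha(Z)$ be Saito's minimal exponent of the hypersurface $\{s=0\}$, computed in smooth charts of $\cV$. It refines the log canonical threshold, and it is infinite exactly when $Z$ is quasi-smooth.

\begin{main}\label{C}
Assume that the triangulations of $P$ and $Q$ use all lattice points, and that both Laurent polynomials are general. Then $\widetilde\alpha(Z)=\widetilde\alpha(Z^\vee)$.
\end{main}

In particular, \eqref{test} holds as soon as one of the two hypersurfaces is quasi-smooth. We do not obtain a necessary and sufficient condition for \eqref{test} itself.

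Section 3 introduces a Koszul complex with two gradings that are exchanged by the duality. Section 4 collects the facts on twisted cohomology that we need. The key step is in Section 5, where we identify one of the two gradings with the weight. Theorems \ref{B}, \ref{A} and \ref{C} are proved in Sections 6, 7 and 8. Section 9 lists open questions.

We use Saito's theory of mixed Hodge modules \cite{Sai88,Sai90} throughout. Direct images of complexes are derived. The intersection complex $\IC(Y)$ is normalized to be $\Q$ in degree $0$ on the smooth locus of $Y$.

\section{Main combinatorial objects}

Let $\bar M$ and $\bar N$ be dual lattices of rank $D$. A $D$-dimensional cone is \emph{Gorenstein} if it is generated by finitely many lattice points on which an integral linear function $\deg$ equals $1$.

\begin{defi}
A \emph{Gorenstein pair} $(K,C)$ consists of Gorenstein cones $K\subset\bar M_\R$ and $C\subset\bar N_\R$ such that $C$ is contained in the dual cone $K^\vee$.
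\end{defi}

We write $\theta$ for faces of $K$ and $\eta$ for faces of $C$, and put $\theta^*=K^\vee\cap\theta^\perp$. The dual cone $K^\vee$ need not be Gorenstein.

For a face $\theta$ put $h^*(\theta;t)=(1-t)^{\dim\theta}\sum_{m\in\theta\cap\bar M}t^{\deg m}$. The polynomials $\widetilde S(\theta;t)=\sum_i\widetilde S_i(\theta)t^i$ of Borisov and Mavlyutov \cite{BM03} are determined by
\begin{equation}\label{Stilde}
h^*(\theta;t)=\sum_{\theta'\preceq\theta}\widetilde S(\theta';t)\,g(\theta/\theta';t).
\end{equation}
Here $g(\sigma;t)$ is Stanley's $g$-polynomial. It is the Poincar\'e polynomial, with $t$ in degree $2$, of the stalk of $\IC$ at the fixed point of the affine toric variety of $\sigma$. We use the same notation for faces of $C$.

We regard a fan $\Delta$ as a finite topological space whose open sets are the subfans, and we regard a cone as the fan of its faces. For a complex $\cM$ on the toric variety $X_\Delta$ that is equivariant for the torus $T$, put
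\[
{\bf H}(\cM)(\Delta')=H^*_T(X_{\Delta'},\cM)\otimes\C\qquad(\Delta'\subset\Delta).
\]
By definition, ${\bf H}$ commutes with direct images under toric morphisms that are the identity on $T$. If $\cM$ is the intersection complex of the orbit closure of $\sigma\in\Delta$, then ${\bf H}(\cM)$ is a flabby sheaf concentrated in even degrees. After halving degrees, it is the minimal sheaf $\cL_\sigma$ of graded modules over the polynomial functions which originates at $\sigma$ \cite{BBFK02,BL03}.

Let $\Delta$ be a fan with support in $K^\vee$. Let $\Phi(\Delta)\subset K\times\Delta$ be the open set of pairs of orthogonal cones. For a face $\theta\preceq K$ and a sheaf $\cF$ of graded modules over the polynomial functions on $\Delta$, put
\[
\cC_\theta(\cF)=\Gamma\big(\Phi(\Delta),\cL_\theta\boxtimes\cF\big)\otimes\Lambda^*\bar M_\C,
\qquad
\partial=\sum_i\big(n_i\otimes(m_i\wedge)+m_i\otimes\iota_{n_i}\big).
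\]
Here $(m_i)$ and $(n_i)$ are dual bases of $\bar M$ and $\bar N$. The element $n_i$ acts on $\cL_\theta$, and $m_i$ acts on $\cF$, as a linear function. We have $\partial^2=0$, because $\sum n_im_i$ vanishes on all cones of $\Phi(\Delta)$.

Consider an element of degree $a$ in $\cL_\theta$, degree $b$ in $\cF$, and degree $\lambda$ in the exterior algebra. Its \emph{degree} $k$ and its \emph{defect} $\delta$ are
\[
k=\lambda+2b,\qquad \delta=\lambda-2a-\dim\theta.
\]
The differential raises $k$ by one and lowers $\delta$ by one.

\begin{defi}
For $\theta\preceq K$ and $\eta\preceq C$, take $\Delta=C$. Let $c_{j,\delta}(\theta,\eta)$ be the dimension of the cohomology of $\cC_\theta(\cL_\eta)$ in defect $\delta$ and degree $k=D-\dim\eta-j$.
\end{defi}

These numbers vanish unless $\theta\perp\eta$. We will see in Theorem \ref{weights} that they are finite.

\begin{prop}\label{sym}
One has $c_{j,\delta}(\theta,\eta)=c_{\delta,j}(\eta,\theta)$, where the right hand side is computed for the pair $(C,K)$.
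\end{prop}

\begin{proof}
Contraction with a volume form gives isomorphisms $\Lambda^\lambda\bar M_\C\cong\Lambda^{D-\lambda}\bar N_\C$. They take $m_i\wedge$ to $\iota_{m_i}$ and $\iota_{n_i}$ to $n_i\wedge$, so they identify the two complexes. The gradings
\[
j=(D-\lambda)-2b-\dim\eta,\qquad\delta=\lambda-2a-\dim\theta
\]
are exchanged.
\end{proof}

The next statement is \cite[Proposition 2.4]{Bor14}, written with $\Lambda^*\bar M_\C$ instead of $\Lambda^*\bar N_\C$. It holds for arbitrary dual strictly convex cones.

\begin{prop}[Borisov]\label{borisov}
Let $\Delta=K^\vee$. The complex $\cC_\theta(\cL_\sigma)$ is acyclic if $\sigma\ne\theta^*$. For $\sigma=\theta^*$, its cohomology is one-dimensional, of degree $\dim\theta$ and defect $0$.
\end{prop}

\begin{rem}\label{exact}
We need two formal properties of $\cC_\theta$.

(a) Let $\varphi\colon\Delta\to K^\vee$ send a cone to the smallest face containing it. Then $\Phi(\Delta)$ is the preimage of $\Phi(K^\vee)$. Hence $\cC_\theta(\varphi_*\cF)=\cC_\theta(\cF)$.

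(b) A flabby sheaf of vector spaces on a fan is a direct sum of constant sheaves on stars of cones. So exterior products of flabby sheaves are flabby. It follows that $\cC_\theta$ takes bounded exact sequences of flabby sheaves to exact sequences.
\end{rem}

\section{Twisted cohomology}

Let $f$ be a regular function on a variety $Y$. The variety
\[
\widetilde Y=\{(y,x)\in Y\times\C^*\mid x^2=1+f(y)\}
\]
is \'etale over $Y$ and has the involution $x\mapsto-x$. For a complex of mixed Hodge modules $\cM$ on $Y$, we define the \emph{twisted cohomology} as the anti-invariant part
\[
\HH^k(Y,\cM)=H^k(\widetilde Y,\cM)^-,\qquad \HH^k_c(Y,\cM)=H^k_c(\widetilde Y,\cM)^-.
\]
We omit $\cM$ when it is $\Q$. For $f=0$ this is ordinary cohomology. By \'etale base change, $\HH(Y,\cM)=\HH(Y',\pi_*\cM)$ for every morphism $\pi\colon Y\to Y'$ compatible with the functions. The same holds for $\HH_c$ and $\pi_!$.

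The first statement is a form of the usual Cayley trick.

\begin{prop}\label{cayley}
Let $\cV$ be a proper Deligne--Mumford stack, and let $s$ be a section of a line bundle $L$ with zero locus $Z$. Let $p\colon X\to\cV$ be the total space of $L^{-1}$, with the function defined by $s$.

{\rm (a)} One has $\HH^k_c(X,p^*\cM)\cong H^{k-2}(Z,\cM|_Z)(-1)$.

{\rm (b)} If $\cV$ is smooth, the intersection form on $\HH^*_c(X)$ corresponds to $-2$ times the form on $H^*(Z)$ defined by the virtual class of $Z$.
\end{prop}

\begin{proof}
(a) Let $r\colon\widetilde X\to\cV$ be the projection. Over a point outside $Z$, the fibre of $r$ is $\C^*$, and the involution acts trivially on its cohomology. Over $Z$, the space $\widetilde X$ consists of two copies of $L^{-1}$. Therefore $(r_!\Q)^-\cong\Q_Z(-1)[-2]$, and we apply the projection formula.

(b) The map $r$ is smooth of relative dimension one. The cup product on $(r_!\Q)^-$, followed by the trace, is a morphism $\Q_Z(-2)[-4]\to\Q_\cV(-1)[-2]$. This is a class $\epsilon\in H^2_Z(\cV,\Q(1))$, and the form in question is $(\alpha,\beta)\mapsto\int\alpha\beta\epsilon$.

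The construction of $\epsilon$ commutes with base change. So $\epsilon$ is pulled back from the universal section on $[\C/\C^*]$, where it is a multiple of the Thom class. The multiple is found by restriction to $\{s=0\}$. There $\widetilde X$ is two copies of $L^{-1}$, and $\epsilon=2c_1(L^{-1})$.
\end{proof}

Now fix a Gorenstein pair $(K,C)$ and a linear combination $f$ of the monomials of degree one in $K$. We assume that $f$ is \emph{nondegenerate}: for every face $\theta\neq0$, the $\theta$-part of $f$ is nonzero and defines a smooth or empty hypersurface in the torus. Then $f$ is a regular function on
\[
A=\Spec\C[K\cap\bar M]
\]
and on every toric variety over $A$. The orbit closures in $A$ are the varieties $A_\theta=\Spec\C[\theta\cap\bar M]$. They correspond to the faces $\theta^*$ of $K^\vee$.

\begin{prop}\label{R}
The twisted cohomology $R(\theta)=\HH^*(A_\theta,\IC(A_\theta))$ is concentrated in degree $\dim\theta$ and is pure of weight $\dim\theta$. Its Hodge numbers are $h^{\dim\theta-i,i}=\widetilde S_i(\theta)$.
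\end{prop}

\begin{proof}
The case $\theta=0$ is trivial. Otherwise $A_\theta$ is the cone over a projective toric variety $\P_\theta$ with an ample line bundle $L$. The polynomial $f$ defines a hypersurface $Z_\theta\subset\P_\theta$ transversal to all orbits. The total space $X$ of $L^{-1}$ maps to $A_\theta$ by contracting the zero section.

By the decomposition theorem, the direct image of $\IC(X)$ is the sum of $\IC(A_\theta)$ and of the space $c_1(L)\cdot\IH^*(\P_\theta)$, placed at the vertex. By Proposition \ref{cayley}(a),
\[
\IH^{k-2}(Z_\theta)(-1)\cong\HH^k_c(A_\theta,\IC(A_\theta))\oplus c_1(L)\cdot\IH^{k-2}(\P_\theta).
\]
By the Lefschetz theorems, the last summand is isomorphic to the part of the left hand side that comes from $\P_\theta$. So the first summand vanishes for $k\ne\dim\theta$. For $k=\dim\theta$, it is the vanishing intersection cohomology of $Z_\theta$, twisted by $\Q(-1)$. Its Hodge numbers are the coefficients of $\widetilde S(\theta;t)$ \cite{BB96,BM03}. Poincar\'e duality gives the statement for $\HH^*$.
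\end{proof}

The following consequence of the Hodge--Riemann relations is standard.

\begin{prop}\label{affine}
Let $U$ be an affine variety of pure dimension $m$. The image of $\IH^k_c(U)\to\IH^k(U)$ is zero for $k\neq m$, and it equals $W_m\IH^m(U)$ for $k=m$.
\end{prop}

\begin{proof}
The first claim is Artin's vanishing theorem. Let $\overline U$ be the closure of $U$ in a projective embedding. The group $H^{m-1}(\overline U\setminus U,\IC(\overline U))$ has weights at most $m-1$. So $\Gr^W_m\IH^m_c(U)$ is a Hodge substructure $S\subset\IH^m(\overline U)$. Its dual is $W_m\IH^m(U)$, and the map between them is given by the intersection form on $S$.

The hyperplane class vanishes on $U$, so it annihilates $S$. Thus $S$ consists of primitive classes, and the form is nondegenerate on $S$ by the Hodge--Riemann relations.
\end{proof}

\begin{rem}\label{dt}
We use the decomposition theorem for toric maps \cite[Theorem 5.1]{dCMM18}. Let $\pi$ be a proper birational toric morphism, and let $V'$ be an orbit closure in its source. The map from $V'$ to its image has connected fibres. Hence $\pi_*\IC(V')$ is a direct sum of complexes $\IC(V'')(-i)[-2i]$, where the $V''$ are orbit closures in the target. The multiplicity spaces are of Tate type, since they are summands of the stalks. The decomposition also holds in the equivariant derived category \cite{BeL94}.
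\end{rem}

\section{The weight filtration}

Let $Y=\Spec\C[C^\vee\cap\bar M]$ be the affine toric variety of the cone $C$. Let $Y_\eta$ be the orbit closure of a face $\eta$, so that $\dim Y_\eta=D-\dim\eta$. The inclusion $C\subset K^\vee$ gives a birational morphism $Y\to A$. It is proper only when $C=K^\vee$, and in that case the next theorem reduces to Proposition \ref{R}.

\begin{thm}\label{weights}
Let $\eta\preceq C$, let $k,\delta\in\Z$, and put $j=D-\dim\eta-k$. Then
\[
\Gr^W_{k+\delta}\HH^k(Y_\eta,\IC(Y_\eta))\cong\bigoplus_{\theta\preceq K}R(\theta)(-i_\theta)^{\oplus c_{j,\delta}(\theta,\eta)},
\qquad 2i_\theta=k+\delta-\dim\theta.
\]
All numbers $c_{j,\delta}(\theta,\eta)$ are finite, and they vanish for $\delta<0$.
\end{thm}

\begin{proof}
We resolve $\IC(Y_\eta)$ by complexes that are proper over $A$. Then we compute both sides from the same multiplicity spaces.

\emph{Step 1: a compactification over $A$.} Let $\rho_1,\dots,\rho_s$ be the rays of $K^\vee$ that are not contained in $C$. Start with the fan of faces of $C$ and add these rays one at a time. At each step, join the new ray to all cones lying in those facets of the current support which are visible from it.

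The result is a fan $\Delta$ with support $K^\vee$ that contains $C$ as a cone. By induction, every cone of $\Delta$ has the form
\[
\eta'+\rho_J=\eta'+\sum_{i\in J}\rho_i,\qquad\eta'\preceq C,
\]
where the $\rho_i$, $i\in J$, are linearly independent modulo the span of $\eta'$.

Put $\overline Y=X_\Delta$. We have an open embedding $u\colon Y\to\overline Y$ and a proper birational morphism $\bar\pi\colon\overline Y\to A$. The affine chart of $\eta'+\rho_J$ is the quotient of a product $U_{\eta'}\times\C^J\times(\C^*)^r$ by a finite subgroup of its torus. Here $U_{\eta'}$ is the affine toric variety of $\eta'$ in its own span. In this chart, $Y$ is the complement of the coordinate hyperplanes in $\C^J$.

Let $\overline Y_I$ be the orbit closure of $\eta+\rho_I$ if this is a cone of $\Delta$, and let it be empty otherwise. Put
\[
\cG^{-l}=\bigoplus_{|I|=l}\IC(\overline Y_I)(-l)[-2l].
\]
In each chart, $u_*\IC(Y_\eta)$ is the exterior product of an intersection complex with the direct image from the complement of a normal crossing divisor. So its weight filtration is given by Deligne's description, and the graded pieces are the complexes $\cG^{-l}[l]$. The connecting morphisms $\cG^{-l}\to\cG^{-l+1}$ are the alternating sums of Gysin morphisms. They make $\cG^\bullet$ a complex of objects of the derived category. All of this is torus equivariant.

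By Remark \ref{dt},
\begin{equation}\label{mult}
\bar\pi_*\cG^{-l}\cong\bigoplus_{\theta,i}\IC(A_\theta)(-i)[-2i]\otimes\mu^{-l}_{\theta,i}.
\end{equation}
The finite-dimensional vector space $\mu^{-l}_{\theta,i}$ is the multiplicity space of $\IC(A_\theta)[\dim\theta]$ in the perverse cohomology of degree $\dim\theta+2i$. It is therefore functorial, and we obtain complexes $\mu^\bullet_{\theta,i}$.

\emph{Step 2: the Hodge side.} The weight filtration of $u_*\IC(Y_\eta)$ gives a spectral sequence of mixed Hodge structures
\[
E_1^{-l,w}=\HH^w(A,\bar\pi_*\cG^{-l})\ \Longrightarrow\ \HH^{w-l}(Y_\eta,\IC(Y_\eta)).
\]
By Proposition \ref{R}, only the perverse cohomology of degree $w$ in \eqref{mult} contributes to $E_1^{-l,w}$. Hence we have an identification of complexes
\[
E_1^{\bullet,w}=\bigoplus_{\dim\theta+2i=w}R(\theta)(-i)\otimes\mu^\bullet_{\theta,i}.
\]
This row is pure of weight $w$. So the spectral sequence degenerates at $E_2$, and
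\begin{equation}\label{hodge}
\Gr^W_{k+\delta}\HH^k(Y_\eta,\IC(Y_\eta))\cong\bigoplus_{\dim\theta+2i=k+\delta}R(\theta)(-i)\otimes H^{-\delta}(\mu^\bullet_{\theta,i}).
\end{equation}

\emph{Step 3: the combinatorial side.} Applying ${\bf H}$, we get a complex of flabby sheaves ${\bf H}(\cG^\bullet)$ on $\Delta$. It has an augmentation to the flabby sheaf ${\bf H}(u_*\IC(Y_\eta))=u_*\cL_\eta$.

By the description of the charts, the stalk of ${\bf H}(\cG^\bullet)$ at $\eta'+\rho_J$ is the tensor product of $\cL_\eta(\eta')$ with the Koszul complex of the variables in $\C[z_i: i\in J]$. This is a resolution of $\cL_\eta(\eta')$, which is the stalk of $u_*\cL_\eta$. Thus ${\bf H}(\cG^\bullet)$ is a bounded resolution of $u_*\cL_\eta$.

Fix $\theta$. By Remark \ref{exact}, the complex $\cC_\theta(\cL_\eta)$ is quasi-isomorphic to the total complex of $\cC_\theta({\bf H}(\bar\pi_*\cG^\bullet))$. By the equivariant form of \eqref{mult}, the sheaf ${\bf H}(\bar\pi_*\cG^{-l})$ is the direct sum of the sheaves $\cL_{\theta'^*}\otimes\mu^{-l}_{\theta',i}$, with generators in degree $i$.

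Proposition \ref{borisov} now shows that the $\partial$-cohomology of the $l$-th column is $\bigoplus_i\mu^{-l}_{\theta,i}$. Its $i$-th summand has degree $\dim\theta+2i$ and defect $0$. The induced differential preserves the degree, and hence preserves $i$. So it comes from the components of the Gysin morphisms between copies of the same complex $\IC(A_\theta)[-2i]$. These components are scalars, and they are the same scalars that define the differential of $\mu^\bullet_{\theta,i}$.

Both differentials of the double complex preserve $w=\text{degree}+\text{defect}$. For fixed $w$, the $\partial$-cohomology lies in a single row, namely in degree $w$. Its $l$-th term contributes to total degree $w-l$. Therefore the cohomology of $\cC_\theta(\cL_\eta)$ in degree $k$ and defect $\delta$ is $H^{-\delta}(\mu^\bullet_{\theta,i})\otimes\C$, where $\dim\theta+2i=k+\delta$. Comparison with \eqref{hodge} finishes the proof.
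\end{proof}

\section{Mirror duality for Gorenstein pairs}

Let $\Sigma$ be a simplicial subdivision of $C$ whose rays are generated by lattice points of degree one. Let $\pi\colon X=X_\Sigma\to Y$ be the corresponding crepant morphism. The pair $(X,f)$ is the Landau--Ginzburg model of $(K,C)$.

Its sectors are indexed, as in Section 2, by the lattice points $\nu=\sum t_i\nu_i$ with $0<t_i<1$, where the $\nu_i$ generate a cone of $\Sigma$. Let $X_\nu$ be the orbit closure of this cone. Put
\[
\mathcal O=\bigoplus_\nu\pi_*\Q_{X_\nu}(-\deg\nu)[-2\deg\nu],
\qquad
\HH^k_\orb(X)=\HH^k(Y,\mathcal O),
\]
and define $\HH^k_{c,\orb}(X)=\HH^k_c(Y,\mathcal O)$. The \emph{perverse filtration} $\Pi_r$ on $\HH^k_\orb(X)$ is the image of $\HH^k(Y,{}^p\tau_{\le r}\mathcal O)$.

\begin{defi}\label{numbers}
For $k=p+q$ we set
\[
h^{p,q}_{j,\delta}(K,C)=\dim\Gr_F^p\Gr^W_{k+\delta}\Gr^\Pi_{k+j}\HH^k_\orb(X).
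\]
\end{defi}

\begin{prop}\label{orbdec}
One has $\mathcal O\cong\bigoplus_{\eta\preceq C}\bigoplus_\beta\IC(Y_\eta)(-\beta)[-2\beta]^{\oplus\widetilde S_\beta(\eta)}$.
\end{prop}

\begin{proof}
Each $X_\nu$ is simplicial, so $\Q_{X_\nu}=\IC(X_\nu)$. By Remark \ref{dt}, a decomposition of this form exists with some multiplicities. We find them from the stalks.

Take a point in the orbit of a face $\eta'$. The fibre of $\pi$ over it is a union of tori of dimension $\dim\eta'-\dim\tau$. Here $\tau\in\Sigma$ runs over the cones whose relative interior $\tau^\circ$ lies in $\eta'^\circ$. The sum of $t^{\deg\nu}$ over all sectors $X_\nu$ containing the orbit of $\tau$ is $h^*(\tau;t)$. So the Poincar\'e polynomial of the stalk of $\mathcal O$, which is pure and of Tate type, equals
\[
\sum_{\tau^\circ\subset\eta'^\circ}(t-1)^{\dim\eta'-\dim\tau}h^*(\tau;t)
=(t-1)^{\dim\eta'}\sum_{\nu\in\eta'^\circ\cap\bar N}t^{-\deg\nu}=h^*(\eta';t).
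\]
Both equalities follow from Ehrhart reciprocity. The stalk of $\IC(Y_\eta)$ has Poincar\'e polynomial $g(\eta'/\eta;t)$. The claim now follows from \eqref{Stilde}.
\end{proof}

\begin{thm}\label{formula}
Put $e=D-\dim\theta-\dim\eta$. For all $j$ and $\delta$, the polynomial $\sum_{p,q}h^{p,q}_{j,\delta}(K,C)\,u^pv^q$ equals
\begin{equation}\label{mainformula}
\sum_{\theta\perp\eta}c_{j,\delta}(\theta,\eta)\;
u^{\dim\theta+\frac{e+\delta-j}2}\,v^{\frac{e-\delta-j}2}\;
\widetilde S(\theta;v/u)\,\widetilde S(\eta;uv).
\end{equation}
Moreover, the Hodge numbers of the image of $\HH^*_{c,\orb}(X)\to\HH^*_\orb(X)$ are the numbers $h^{p,q}_{0,0}(K,C)$.
\end{thm}

\begin{proof}
The summand $\IC(Y_\eta)(-\beta)[-2\beta]$ of $\mathcal O$ lies in perverse degree $\dim Y_\eta+2\beta$. So its contribution with index $j$ is the twist by $\Q(-\beta)$ of the group $\HH^{\dim Y_\eta-j}(Y_\eta,\IC(Y_\eta))$.

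By Theorem \ref{weights}, the part of this group with index $\delta$ consists of $c_{j,\delta}(\theta,\eta)$ copies of $R(\theta)(-i)$ for each $\theta$, where $2i=e+\delta-j$. By Proposition \ref{R}, the Hodge polynomial of $R(\theta)(-i-\beta)$ is
\[
u^{\dim\theta}\,\widetilde S(\theta;v/u)\,(uv)^{i+\beta}.
\]
The degree of a class is its weight minus $\delta$, which gives an extra factor $v^{-\delta}$. Summing over $\beta$, we obtain \eqref{mainformula}.

For the last claim, apply Proposition \ref{affine} to the affine varieties $\widetilde Y_\eta$. In each summand of $\mathcal O$, the image is the part of middle degree and lowest weight. This is the part with $j=\delta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
In \eqref{mainformula}, replace $u$ by $u^{-1}$ and multiply by $u^D$. The term of $(\theta,\eta)$ becomes
\[
c_{j,\delta}(\theta,\eta)\;u^{\dim\eta+\frac{e+j-\delta}2}\,v^{\frac{e-\delta-j}2}\;\widetilde S(\eta;v/u)\,\widetilde S(\theta;uv).
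\]
By Proposition \ref{sym}, this is the term of $(\eta,\theta)$ in the formula for $h^{p,q}_{\delta,j}(C,K)$.
\end{proof}

\begin{rem}
If $C=K^\vee$, then by Proposition \ref{borisov} only the terms with $\eta=\theta^*$ and $j=\delta=0$ survive. We recover the formula of Borisov and Mavlyutov \cite{BM03}. In general there is no duality between the faces of $K$ and those of $C$. The numbers $c_{0,0}(\theta,\eta)$ take its place.
\end{rem}

\section{Calabi--Yau hypersurfaces}

Let $(P,Q)$ be a good pair. Put $\bar M=M\oplus\Z$ and $\bar N=N\oplus\Z$, so that $D=n+2$. The cones $K$ and $C$ over $P\times\{1\}$ and $Q\times\{1\}$ form a Gorenstein pair. The triangulation of $Q$ gives a subdivision $\Sigma$ of $C$. The stack of $X=X_\Sigma$ is the total space of $L^{-1}$ over $\cV$, and $f$ is the function defined by $s$.

\begin{proof}[Proof of Theorem \ref{A}]
A sector $\nu=\sum t_i\nu_i$ of $\cV$ corresponds to the sector
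\[
\bar\nu=\sum t_i(\nu_i,1)+t_0(0,1)
\]
of $X$, where $t_0\in[0,1)$ is chosen to make $t_0+\sum t_i$ an integer. This correspondence is a bijection.

If $t_0=0$, then $\deg\bar\nu=a_\nu$, and $X_{\bar\nu}$ is the total space of $L^{-1}$ over $V_\nu$. Proposition \ref{cayley} gives $\HH^k_c(X_{\bar\nu})\cong H^{k-2}(Z_\nu)(-1)$.

If $t_0>0$, then $\deg\bar\nu=a_\nu+1$, and $X_{\bar\nu}=V_\nu=Z_\nu$. The function $f$ vanishes on it, so $\HH^k_c(X_{\bar\nu})=H^k(Z_\nu)$.

Together these give
\begin{equation}\label{LGCY}
\HH^{k+2}_{c,\orb}(X)\cong H^k_\orb(Z)(-1).
\end{equation}
By Proposition \ref{cayley}(b), this isomorphism identifies the intersection forms in each sector, up to a nonzero factor.

The varieties $\widetilde X_{\bar\nu}$ have quotient singularities and so satisfy Poincar\'e duality. Hence the radical of the form on $\HH^*_c(X_{\bar\nu})$ is the kernel of the map to $\HH^*(X_{\bar\nu})$. Thus $H^k_\pure(Z)(-1)$ is the image of $\HH^{k+2}_{c,\orb}(X)\to\HH^{k+2}_\orb(X)$. By Theorems \ref{formula} and \ref{B},
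\[
h^{p,q}_\pure(Z)=h^{p+1,q+1}_{0,0}(K,C)=h^{n-p+1,q+1}_{0,0}(C,K)=h^{n-p,q}_\pure(Z^\vee).
\]
Formula \eqref{mainformula} involves neither the triangulations nor the coefficients of $s$.
\end{proof}

\begin{coro}\label{minimal}
Let $P$ be any lattice polytope with $F(P)=\{0\}$, and let $Q=\Conv(P^*\cap N)$. All minimal models $\widehat Z$ of nondegenerate hypersurfaces with Newton polytope $P$ constructed in \cite{Bat20} have the same pure Hodge numbers. These are mirror to the pure Hodge numbers of $Z^\vee$. If $P=\Conv(Q^*\cap M)$, so that $(P,Q)$ is a Mavlyutov pair, then one can take for $Z^\vee$ any such minimal model for $Q$.
\end{coro}

\begin{proof}
In the notation of \cite{Bat20}, the support of the Fine interior is the set of nonzero lattice points of $Q$, and the canonical hull of $P$ is $Q^*$. So the minimal models constructed there are the hypersurfaces $Z$ given by the triangulations of $Q$ that use all lattice points. Apply Theorem \ref{A}.
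\end{proof}

\begin{prop}\label{smooth}
If $Z$ is quasi-smooth, then $H^*_\pure(Z)=H^*_\orb(Z)$ and $h^{p,q}_\pure(Z)=h^{p,q}_{\rm st}(Z)$.
\end{prop}

\begin{proof}
The smooth stack $\{s=0\}$ has trivial canonical bundle. Its sectors are the $Z_\nu$, their ages are the $a_\nu$, and the virtual classes are the fundamental classes. So $H^*_\orb(Z)$ is the Chen--Ruan cohomology, and the intersection form is nondegenerate. The stabilizers act with determinant one, so $Z$ has Gorenstein quotient singularities. For such varieties, orbifold and stringy Hodge numbers coincide \cite{Yas04}.
\end{proof}

\begin{ex}
Consider the polytope from \cite[\S10.2]{Bat20}:
\[
P=\{x\in\R^4\mid x_i\ge-1,\ \ x_1+x_2+x_3+x_4\le1,\ \ x_1\le2\}.
\]
Here $Q$ is the convex hull of $e_1,\dots,e_4$ and $-\sum e_i$, and $Z\subset\P^4$ is a quintic with one node. Both its pure and its stringy Hodge numbers are $(h^{1,1},h^{2,1})=(1,100)$.

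The hypersurface $Z^\vee$ is birational to the mirror quintic. Its stringy Hodge numbers are $(101,1)$, so \eqref{test} fails. By Theorem \ref{A}, its pure Hodge numbers are $(100,1)$.

Theorem \ref{B} explains the difference. The node produces a class of weight $2$ in $H^3(Z)$. By \eqref{LGCY} and duality, it contributes to $h^{3,2}_{0,1}(K,C)$. Its mirror contributes to $h^{2,2}_{1,0}(C,K)$. This is a class in the fourth orbifold homology of $Z^\vee$ which does not come from $H^2_\orb(Z^\vee)$. So the cycle that vanishes on one side corresponds to an extra divisor class on the other, as Morrison's picture predicts.

The example also shows that pure Hodge numbers are not birational invariants. They belong to the pair $(P,Q)$.
\end{ex}

\section{Singularities of mirror hypersurfaces}

We now make the assumptions of Theorem \ref{C}. Put $\cA=P\cap M$. For $a\in\cA$ and $b\in Q\cap N$ write
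\[
\bar a=(a,1),\qquad\bar b=(b,1),\qquad E_{ab}=\<\bar a,\bar b\>\in\Z_{\ge0}.
\]
We identify a cone of the fan of $V$ with the set $I$ of its generators. In the smooth chart of $I$, the monomial $a$ is $\prod_{b\in I}y_b^{E_{ab}}$ times a unit, and the orbit $O_I$ is given by $y_b=0$ for $b\in I$.

Let $\cA_b(I)$ be the set of monomials equal to $y_b$ times a unit. Put
\[
I_1=\{b\in I\mid\cA_b(I)\ne\emptyset\},\qquad I_2=I\setminus I_1.
\]
We call $I$ \emph{singular} if the general hypersurface has a singular point on $O_I$. If some monomial is a unit in the chart, then $I$ is not singular, by Bertini's theorem. Otherwise, the singular points on $O_I$ are the common zeros of $|I_1|$ general Laurent polynomials with supports $\cA_b(I)$. These zeros are transversal. By Bernstein's theorem, they exist exactly when
\begin{equation}\label{hall}
\text{there are }a_b,a_b'\in\cA_b(I)\ (b\in I_1)\text{ with linearly independent }a_b-a_b'.
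\end{equation}

Call $t\in\R^I_{\ge0}$ \emph{feasible} if every $a\in\cA$ has weight $\sum_bt_bE_{ab}\ge1$. Let $\gamma(I)$ be the minimum of $\sum t_b$ over all feasible $t$. This is the log canonical threshold along $O_I$ of the monomial ideal generated by $\cA$. It can only decrease when $I$ grows. Let $\gamma$ be the minimum of $\gamma(I)$ over all singular $I$, with $\gamma=\infty$ if there are none.

\begin{prop}\label{exponent}
One has $\widetilde\alpha(Z)=\gamma$.
\end{prop}

\begin{proof}
At a singular point of a hypersurface, and for any positive weights of the coordinates, the minimal exponent is at most the sum of the weights divided by the weighted order of the equation \cite[Proposition 2.1]{CDM24}. Apply this at a singular point on $O_I$, with weights $t_b+\varepsilon$ for the $y_b$ and $\varepsilon$ for the other coordinates. We get $\widetilde\alpha(Z)\le\gamma$.

The orbits with $\gamma(I)\ge\gamma$ form an open set that contains all singular points. On this set the monomial ideal has log canonical threshold at least $\gamma$. The minimal exponent of a general linear combination of generators of an ideal is at least the threshold of the ideal; see \cite{MP20,Mus22}. So $\widetilde\alpha(Z)\ge\gamma$.
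\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $\gamma^\vee$ be the corresponding number for $Z^\vee$. By symmetry, it suffices to prove $\gamma^\vee\le\gamma$ when $\gamma<\infty$. Choose a singular $I$ with $\gamma(I)=\gamma$, minimal under inclusion. Write $\cA_b=\cA_b(I)$.

\emph{Step 1: there is an optimal $t$ with all $t_b>0$.} An optimal $t$ has all $t_b\le1$. Hence $t_b=1$ whenever $y_b$ is the only variable of positive weight in some monomial and occurs there linearly. In particular, $t_b=1$ for $b\in I_1$.

Take an optimal $t$ with the largest support $I'$, and suppose that $U=I\setminus I'$ is nonempty. By the minimality of $I$, no cone $I''$ with $I'\subset I''\subsetneq I$ is singular. The stratum $\{y_b=0:b\in I'\}$ lies in $Z$. The singular points on it are defined by the $|I'_1|$ partial derivatives with respect to $y_b$, $b\in I_1'$. In the chart of $I$ all these points lie on $O_I$, so they have codimension $|U|+|I_1|$ in the stratum. Therefore $|I_1'\setminus I_1|\ge|U|$.

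Choose $|U|$ elements $b\in I'_1\setminus I_1$. Decrease their weights, which equal $1$, by a small $\varepsilon$, and give the elements of $U$ weight $\varepsilon$. A monomial of weight exactly $1$ that involves a chosen $y_b$ lies in $\cA_b(I')$. It must also involve a variable from $U$, because $b\notin I_1$. So the new vector is feasible and optimal, and it has larger support. This is a contradiction.

Fix such a $t$, and let $\Gamma\subset\cA$ be the set of monomials of weight exactly $1$. The weight of $a$ is $\<a,\sum t_bb\>+\gamma$, and $0$ is interior to $P$. So $\gamma>1$, and $\Gamma$ is the set of lattice points of a proper face of $P$. It is the disjoint union of the sets $\cA_b$, $b\in I_1$, and of a set $\Gamma'$. The monomials in $\Gamma'$ involve no variable from $I_1$ and have degree at least $2$ in the variables from $I_2$.

Since $I$ lies in a facet of $Q$, there is $w\in Q^*$ with $\<w,b\>=-1$ for $b\in I$. Put $\bar m=((\gamma-1)w,\gamma)$ and $o=(0,1)\in\bar N$. Then
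\begin{equation}\label{m}
\<\bar m,o\>=\gamma,\qquad\<\bar m,\bar b\>\ge1\ \ (b\in Q\cap N),\qquad\<\bar m,\bar b\>=1\ \ (b\in I).
\end{equation}

\emph{Step 2: a simplex on the mirror side.} We claim that the triangulation of $P$ has a simplex $J\subset\Gamma$ with the following two properties:
\begin{itemize}
\item $|J\cap\cA_b|\ge2$ for every $b\in I_1$;
\item $\bar m=\sum_{a\in J}\mu_a\bar a$, where $\mu_a\ge0$ unless $a$ belongs to a set $J\cap\cA_b$ with exactly two elements.
\end{itemize}

Let $h\colon\cA\to\Q$ be heights defining the triangulation. Let $\mathcal T$ be the set of $\rho\in\bar N_\R$ such that $h(a)+\<\bar a,\rho\>\ge0$ for all $a\in\Gamma$, with equality for at least two elements of each $\cA_b$, $b\in I_1$. The points $a$ where equality holds always span a simplex of the triangulation.

The set $\mathcal T$ is nonempty. Indeed, by \eqref{hall} a general system with supports $\cA_b$ and with coefficients of valuation $h(a)$ has a solution in Puiseux series. Its valuation gives a $\rho$ for which the minimum over each $\cA_b$ is attained twice. Adding multiples of $\bar b$, $b\in I_1$, makes these minima zero. Adding large multiples of $\bar b$, $b\in I_2$, gives the inequalities on $\Gamma'$.

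We show that $\<\bar m,\cdot\>$ is bounded below on $\mathcal T$. The set $\mathcal T$ is a finite union of nonempty polyhedra, each given by a choice of pairs $a_b,a_b'\in\cA_b$. The differences $a_b-a_b'$ are independent, since these points lie in one simplex. Let $\rho$ be a recession direction of such a polyhedron. Then $\<\bar a,\rho\>\ge0$ on $\Gamma$, with equality at all $a_b$ and $a_b'$.

The vector $\xi=\sum t_b\bar b-o$ is nonnegative on $\cA$ and vanishes exactly on $\Gamma$. By \eqref{m}, $\<\bar m,\xi\>=0$. For small $\varepsilon>0$, the vector $\xi+\varepsilon\rho$ is still nonnegative on $\cA$. Since the fan of $V$ is complete and $t>0$, we can write
\[
\xi+\varepsilon\rho=\sum_{b\in I''}t''_b\bar b-\kappa o,
\]
where $I''\supset I$ is a cone, all $t''_b>0$, and $\kappa>0$. So $t''/\kappa$ is feasible for $I''$, and it gives weight $1$ to all $a_b$ and $a_b'$.

If $\cA_b(I'')$ is nonempty, then $b\in I_1$ and $t''_b\ge\kappa$. This forces $a_b,a_b'\in\cA_b(I'')$. By \eqref{hall}, the cone $I''$ is singular, and so $\sum t''_b\ge\kappa\gamma$. Now \eqref{m} gives
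\[
\varepsilon\<\bar m,\rho\>\ge\sum t''_b-\kappa\gamma\ge0.
\]

Hence $\<\bar m,\cdot\>$ attains its minimum on $\mathcal T$. Let $J$ be the set of equalities at a minimum point. The vectors $\bar a$, $a\in J$, are linearly independent. Small moves that preserve all equalities stay in $\mathcal T$, so $\bar m=\sum_J\mu_a\bar a$. We may also relax any single equality that is not one of exactly two in some $\cA_b$, and so the corresponding $\mu_a$ is nonnegative. This proves the claim.

\emph{Step 3: a singular point of $Z^\vee$.} The simplex $J$ is a cone of the fan of $V^\vee$. In its chart, the monomial $b$ is $\prod_{a\in J}x_a^{E_{ab}}$ times a unit. By \eqref{m},
\begin{equation}\label{mu}
\sum_J\mu_a=\gamma,\qquad\sum_J\mu_aE_{ab}\ge1\ \ (b\in Q\cap N),
\end{equation}
with equality for $b\in I$. In particular, the $\mu_a$ sum to $1$ on each $J\cap\cA_b$, and $0\le\mu_a\le1$ on $J\cap\Gamma'$.

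Put $J^+=\{a\mid\mu_a>0\}$ and $H=\{a\mid\mu_a\ge1\}$. The weights $\min(\mu_a,1)$ on $J^+$ are feasible for $Z^\vee$, and their sum is $\gamma$. So it suffices to find a singular point of the general $Z^\vee$ on the stratum $\Lambda=\{x_a=0: a\in J^+\}$.

By \eqref{mu}, the equation $g$ of $Z^\vee$ vanishes on $\Lambda$, and so does $\partial g/\partial x_a$ for $a\notin H$. It remains to solve the equations $g_a=0$, $a\in H$, where $g_a=(\partial g/\partial x_a)|_\Lambda$. First let $g$ be a general combination of the monomials $b\in I$ only. There are two cases.
\begin{itemize}
\item Let $a\in H\cap\cA_b$. Then no other element of $J\cap\cA_b$ lies in $J^+$, and $g_a$ is a unit times the product of their variables. Choose one of these elements, and call it $a'$.
\item Let $a\in H\cap\Gamma'$. Then $\mu_a=1$. Every monomial $b\in I$ that involves $x_a$ is linear in $x_a$ and involves no other variable from $J^+$. There are at least two such $b$. They form disjoint subsets of $I_2$ for different $a$, and they involve no variable from the sets $J\cap\cA_{b'}$.
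\end{itemize}
Consider the orbit in $\Lambda$ on which exactly the variables from $J^+$ and the chosen $x_{a'}$ vanish. The set $I$ is linearly independent. So the equations of the second kind satisfy the condition \eqref{hall} on this orbit, and they have a transversal common zero on it. At this point all $g_a$, $a\in H$, vanish, and their differentials on $\Lambda$ are independent.

By the implicit function theorem, this zero persists under every small change of the coefficients of $g$, including the addition of the other monomials of $Q$. So the general $Z^\vee$ has a singular point on $\Lambda$, and $\gamma^\vee\le\gamma$.
\end{proof}

\begin{coro}
Let $F(P)=\{0\}$ and $Q=\Conv(P^*\cap N)$. If the minimal model $\widehat Z$ of a general hypersurface with Newton polytope $P$ is quasi-smooth, then the minimal models for $P$ and $Q$ satisfy \eqref{test}.
\end{coro}

\begin{proof}
By Theorem \ref{C}, the hypersurface $Z^\vee$ is quasi-smooth as well. Apply Theorem \ref{A} and Proposition \ref{smooth}. The stringy $E$-function is the same for birational Calabi--Yau varieties with canonical singularities \cite{Bat17}.
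\end{proof}

\begin{rem}
Theorem \ref{C} uses triangulated fans. For the face fans of a good pair, which need not be simplicial, quasi-smoothness is not preserved by the duality \cite{ACG18}.
\end{rem}

\section{Further developments}

\subsection{The stringy test}
We do not know whether a Mavlyutov pair that is not quasi-smooth can satisfy \eqref{test}. The differences between stringy and pure Hodge numbers on the two sides might cancel. It would be useful to compute these differences in terms of the singular cones of Section 8.

\subsection{Other Kodaira dimensions}
The numbers $c_{j,\delta}(\theta,\eta)$ and Proposition \ref{sym} make sense for cones that are not Gorenstein. With irregular Hodge structures in place of $R(\theta)$, one may expect Theorem \ref{B} to hold for all Clarke dual pairs. This would include the Landau--Ginzburg mirrors of hypersurfaces with $\dim F(P)>0$.

\subsection{Products}
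The pure cohomology has a nondegenerate pairing, so it is a natural candidate for the state space of a singular Calabi--Yau hypersurface. We leave open whether it carries a quantum product that corresponds to the Yukawa couplings of the mirror.

\end{document}
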